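\documentclass[10pt, a4paper]{amsart}
\usepackage{amssymb, amsmath}
\usepackage{xspace}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\cat}{{\upshape CAT($0$)}\xspace}
\newcommand{\catk}{{\upshape CAT($\kappa$)}\xspace}
\newcommand{\se}{\subseteq}
\newcommand{\epsi}{\epsilon}
\newcommand{\fhi}{\varphi}
\DeclareMathOperator{\lr}{lr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\spt}{spt}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{rems*}{Remarks}

\begin{document}

\title{Dimension in non-positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The covering dimension of an arbitrary \cat space is shown to be equal to its geometric dimension, as conjectured by Kleiner. In particular, it is determined by compact subsets.
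\end{abstract}

\maketitle

\section{Introduction}
The study of non-positive curvature leads quickly to very large spaces. Asymptotic cones and Tits boundaries are as a rule neither locally compact nor separable, even if one starts from the hyperbolic plane. One would like to know how much of the compact theory survives in such spaces.

The comparison with convex subsets of Hilbert spaces is an unreliable guide. Monod~\cite{Monod} found a bounded complete \cat space with no extreme point, and thus the Krein--Milman theorem is lost. Mazur's theorem is lost as well: three points can have a non-compact closed convex hull~\cite{Goodwin, Lytchak}.

\medskip
We consider here the most basic invariant, the dimension. Write $\dim X$ for the \emph{covering dimension} of a metric space $X$, which is the least $n$ such that every open cover has an open refinement of multiplicity at most $n+1$.

For complete spaces with curvature bounded above, Kleiner~\cite{Kleiner} introduced the \emph{geometric dimension}. This is the smallest function that vanishes on discrete spaces and exceeds by at least one its value on every non-empty space of directions. He proved that it is the supremum of $\dim K$ over all compact subsets $K$~\cite[Thm.~A]{Kleiner}, and it has been the working notion of dimension in the subject ever since. He conjectured that it is simply $\dim X$; see also~\cite[6.B$_2$]{Gromov} and, for a recent account of the conjecture,~\cite[Ch.~14]{AKP}. This is known for separable spaces~\cite{Kleiner, AKP} and for Euclidean buildings~\cite{Lang-Schlichenmaier, Kramer}.

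General topology gives no reason to expect such a statement. There is a separable metric space of positive dimension all of whose compact subsets are zero-dimensional~\cite{Erdos}. There is even a complete metric space of positive dimension all of whose \emph{separable} subsets are zero-dimensional~\cite{Roy}.

\medskip
We shall prove the conjecture. Since the argument does not use angles, it works equally well in the presence of a \emph{conical bicombing}~\cite{Descombes-Lang}. This is a choice of a constant speed geodesic $\sigma_{xy}\colon[0,1]\to X$ from $x$ to $y$, for all $x,y\in X$, such that
$$d\big(\sigma_{xy}(t), \sigma_{x'y'}(t)\big) \leq (1-t)\, d(x,x') + t\, d(y,y').$$
Examples include \cat spaces, Busemann spaces and injective metric spaces~\cite{Lang}.

The dimension will in fact be carried by very special compact sets. Define the \emph{Lipschitz rank} $\lr X$ to be the supremum of all $k\geq 0$ for which there are Lipschitz maps
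$$[0,1]^k \xrightarrow{\ \fhi\ } X \xrightarrow{\ \pi\ } \RR^k$$
such that the image of $\pi\circ\fhi$ has positive Lebesgue measure.

\begin{thm*}
Let $X$ be a non-empty metric space in which every point has a neighbourhood that is \catk for some $\kappa\in\RR$ or that admits a conical bicombing. Then
$$\dim X \ =\ \sup\big\{\dim K : K\se X \text{ compact}\big\}\ =\ \lr X.$$
In particular, the covering dimension of a complete space with curvature bounded above is its geometric dimension.

Moreover, if $X$ admits a conical bicombing and has finite dimension $n$, then the singular homology group $H_n(X,U)$ is free abelian for every open set $U\se X$.
\end{thm*}

This computes the covering dimension of the spaces mentioned at the outset.

\begin{cor*}
{\upshape(a)}~Let $X$ be a proper cocompact \cat space and let $k$ be the maximal dimension of a flat in $X$. Then every asymptotic cone of $X$ has covering dimension $k$, and the Tits boundary of $X$ has covering dimension $k-1$.

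{\upshape(b)}~An ultralimit of spaces with conical bicombings and of covering dimension at most $n$ has covering dimension at most $n$. This applies for instance to the asymptotic cones of any $n$-dimensional Hadamard manifold.

{\upshape(c)}~Every asymptotic cone of the mapping class group of a closed orientable surface of genus $g\geq 2$ has covering dimension $3g-3$.
\end{cor*}

The difficulty in the theorem is the gap between homology and cohomology. Homology is carried by compact sets, whereas dimension is governed by cohomology. If $n$ is the Lipschitz rank, the universal coefficient theorem leaves the group $\mathrm{Ext}(H_n(X,U),\ZZ)$ in degree $n+1$, and compact sets alone do not control it. We shall see that the maximal density of a cycle defines a norm on $H_n(X,U)$. Convexity makes this norm finite and integrality keeps it away from zero. At that point a fact about normed spaces does come to the rescue: by a theorem of Stepr\=ans~\cite{Steprans}, their discrete subgroups are free, whatever their cardinality.

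\begin{rems*}
(i)~The freeness statement is geometric rather than topological. Let $X$ be the one-point compactification of the infinite mapping telescope $U$ of the doubling map of the circle. Then $X$ is compact, two-dimensional, contractible and locally contractible, but $H_2(X,U)\cong\ZZ[1/2]$.

(ii)~For the spaces of the theorem, the small inductive dimension is also equal to $\dim X$, since it lies between $\dim K$ and $\dim X$ for every compact $K$. Likewise $\dim(X\times Y)=\dim X+\dim Y$, because $\dim$ is subadditive and $\lr$ is superadditive under products.

(iii)~Several ingredients have a history. For \catk spaces, the vanishing of homology above the geometric dimension is in~\cite{Kleiner}, and Kramer~\cite{Kramer} showed that open subsets have the homotopy type of simplicial complexes. The Lipschitz rank is modelled on Wenger's asymptotic rank~\cite{Wenger}. Lemma~\ref{lem:detect} below, of which we give a direct proof, also follows from the comparison of currents with singular homology in~\cite{Mitsuishi}. Lemma~\ref{lem:mono} is a version with multiplicities of the monotonicity for supports of top-dimensional cycles due to Bestvina, Kleiner and Sageev~\cite{BKS}.
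\end{rems*}

\section{The lattice of cycles}

Throughout this section, $X$ is a non-empty metric space endowed with constant speed geodesics $\sigma_{xy}\colon[0,1]\to X$ from $x$ to $y$ such that, for some constant $L\geq 1$,
\begin{align}
d\big(\sigma_{xy}(t), \sigma_{x'y'}(t)\big) &\leq L\big((1-t)\, d(x,x') + t\, d(y,y')\big),\label{eq:cone}\\
d\big(w,\sigma_{xy}(t)\big) &\leq \max\big\{d(w,x), d(w,y)\big\}\label{eq:balls}
\end{align}
hold for all $w,x,y,x',y'$ and $t$.

A conical bicombing satisfies~\eqref{eq:cone} with $L=1$, and~\eqref{eq:balls} follows by taking $x'=y'=w$. A ball of radius less than $\pi/4$ in a CAT($1$) space qualifies as well. Indeed, \eqref{eq:balls} holds because balls of radius less than $\pi/2$ are convex~\cite[II.1.4]{Bridson-Haefliger}. On a round hemisphere, the radial contraction by the factor $t$ towards the pole is $(\pi t/2)$-Lipschitz. Moving one endpoint at a time, we deduce~\eqref{eq:cone} with $L=\pi/2$ by comparison.

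Balls $B(x,r)$ are open and homology has integer coefficients. If $z$ is a singular chain, $|z|$ denotes the union of the images of its simplices, which is compact.

\medskip
Define the \emph{straight simplex} $[x_0,\ldots,x_k]\colon\Delta^k\to X$ inductively by $[x_0]=x_0$ and
$$[x_0,\ldots,x_k]\big((1-t)e_0+tq\big) = \sigma_{x_0 y}(t), \qquad y=[x_1,\ldots,x_k](q),$$
where $q$ ranges over the face opposite to the vertex $e_0$. This map is Lipschitz by~\eqref{eq:cone} and its faces are straight. By~\eqref{eq:balls}, its image lies in every ball that contains all $x_i$. Thus, if $P$ is a simplicial complex with totally ordered vertices, any map from the vertices to $X$ has a \emph{straight extension} $P\to X$, which is continuous for the weak topology.

It follows in the usual way that $H_*(X,U)$ can be computed with Lipschitz chains when $U$ is open. Indeed, replacing each singular simplex by the straight simplex on the same vertices is a chain map. The geodesics $\sigma$ provide a chain homotopy to the identity. This homotopy preserves Lipschitz chains and keeps each simplex within any ball containing it. After enough barycentric subdivisions, a given chain in $U$ therefore remains in $U$ under both operations. Consequently every relative cycle is homologous to a Lipschitz one, and a Lipschitz relative cycle that is trivial in $H_*(X,U)$ is of the form $\partial c+u$, with $c$ and $u$ Lipschitz and $|u|\se U$.

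\medskip
We measure chains by regarding them as currents in the sense of Ambrosio and Kirchheim~\cite{Ambrosio-Kirchheim}, in the completion of $X$. Let $k\geq 1$. The current of a Lipschitz $k$-chain $z=\sum_j m_j\fhi_j$ is the functional
$$T_z(f,\pi_1,\ldots,\pi_k)=\sum_j m_j\int_{\Delta^k} (f\circ\fhi_j)\, \det D(\pi\circ\fhi_j),$$
where $f$ is a bounded Lipschitz function and $\pi=(\pi_1,\ldots,\pi_k)$ is a Lipschitz map to $\RR^k$. Its \emph{mass} $\mu_z$ is the least finite Borel measure such that
\begin{equation}\label{eq:mass}
|T_z(f,\pi_1,\ldots,\pi_k)|\leq \prod_{i=1}^k\Lip(\pi_i)\int |f|\,d\mu_z
\end{equation}
holds for all $f$ and $\pi$. The support $\spt\mu_z$ is a compact subset of $|z|$. By minimality, we have
\begin{equation}\label{eq:rules}
\mu_{z+z'}\leq\mu_z+\mu_{z'},\qquad \mu_{mz}=|m|\,\mu_z,\qquad \mu_{h_*z}\leq \Lip(h)^k\, h_*\mu_z
\end{equation}
for $m\in\ZZ$ and for Lipschitz maps $h\colon X\to X$. Stokes' formula reads $T_{\partial c}(f,\pi)=T_c(1,f,\pi)$. For all this, see~\cite[\S2--3]{Ambrosio-Kirchheim}.

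We need one deeper fact, which depends on the coefficients being integers. Define the upper density
$$\Theta_z(x)=\limsup_{r\to 0}\ r^{-k}\mu_z\big(B(x,r)\big).$$
There is a constant $c_k>0$, depending only on $k$, such that
\begin{equation}\label{eq:density}
\Theta_z(x)\geq c_k \quad\text{for $\mu_z$-almost every $x$.}
\end{equation}
Indeed, $T_z$ is integer rectifiable. Hence $\mu_z$ is the restriction of the $k$-dimensional Hausdorff measure to a countably rectifiable set of finite measure, multiplied by a function that is at least $k^{-k/2}$~\cite[Lem.~9.2, Thm.~9.5]{Ambrosio-Kirchheim}. (To apply these results as stated, embed $|z|$ isometrically in $\ell^\infty$.) Such a set has Hausdorff density one at almost all of its points~\cite[Thm.~9]{Kirchheim}, and~\eqref{eq:density} follows.

\medskip
Our first observation is that a non-trivial homology class must have mass.

\begin{lem}\label{lem:detect}
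Let $U\se X$ be open, let $k\geq 1$ and let $z$ be a Lipschitz $k$-chain. If $|\partial z|$ and $\spt\mu_z$ are contained in $U$, then $z$ is trivial in $H_k(X,U)$.
\end{lem}

\begin{proof}
Consider the compact sets $K=|z|$ and $C=|\partial z|\cup\spt\mu_z$. Then $z$ is a cycle of the pair $(K,C)$. Choose $\epsi>0$ such that $B(x,\epsi)\se U$ for all $x\in C$.

The Hausdorff dimension of $K$ is at most $k$ and hence $\dim K\leq k$ by Szpilrajn's theorem~\cite[Ch.~VII]{Hurewicz-Wallman}. Thus $K$ has a finite cover of multiplicity at most $k+1$ by non-empty relatively open sets $V_i$ of diameter less than $\epsi$. Its nerve $P$ has dimension at most $k$. Let $Q\se P$ be the subcomplex of those simplices for which the corresponding intersection of sets $V_i$ meets $C$. Normalizing the functions $\min\{1,d(\cdot,K\setminus V_i)\}$, we obtain a Lipschitz partition of unity $(p_i)$ on $K$ with $\{p_i>0\}=V_i$. It defines a map of pairs $p\colon (K,C)\to(P,Q)$.

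Pick points $x_i\in V_i$ and let $g\colon P\to X$ be the straight extension of $i\mapsto x_i$. If $x$ lies in the intersection corresponding to a simplex, then $g$ maps that simplex into $B(x,\epsi)$. Therefore $g(Q)\se U$, and the geodesic $\sigma$ from $x\in K$ to $g(p(x))$ stays in $B(x,\epsi)$. It follows that the inclusion $(K,C)\to(X,U)$ is homotopic to $g\circ p$ as a map of pairs. It now suffices to show that $p_*z$ is trivial in $H_k(P,Q)$.

Since $P$ has no simplex of dimension $k+1$, a class in $H_k(P,Q)$ is determined by its degrees over the $k$-simplices that are not in $Q$. Let $S$ be such a simplex, with vertices numbered $0,\ldots,k$ and barycentric coordinates $t_0,\ldots,t_k$. Let $m$ be the degree of $p_*z$ over $S$. The function $f=p_0p_1\cdots p_k$ is non-zero exactly on the preimage under $p$ of the interior of $S$. The change of variables formula for Lipschitz maps, with signs~\cite[4.1.26]{Federer}, gives
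$$T_z(f,p_1,\ldots,p_k)=\pm\, m\int_S t_0t_1\cdots t_k\ dt_1\cdots dt_k.$$
Here $f$ and the $p_i$ are extended from $K$ to bounded Lipschitz functions in any way. As $S$ is not in $Q$, the function $f$ vanishes on $C$ and in particular on $\spt\mu_z$. The left hand side is thus zero by~\eqref{eq:mass}, whence $m=0$.
\end{proof}

Assume for the rest of this section that $n=\lr X$ satisfies $1\leq n<\infty$.

Let $k>n$. For all Lipschitz maps $\fhi\colon\Delta^k\to X$ and $\pi\colon X\to\RR^k$, the image of $\pi\circ\fhi$ is a null set. By the area formula, its Jacobian vanishes almost everywhere. Therefore $T_c=0$ for every Lipschitz $k$-chain $c$. This has two consequences. By Lemma~\ref{lem:detect},
\begin{equation}\label{eq:vanish}
H_k(X,U)=0\quad\text{for all $k>n$ and all open $U\se X$.}
\end{equation}
By Stokes' formula,
\begin{equation}\label{eq:boundary}
\mu_{\partial c}=0\quad\text{for every Lipschitz $(n+1)$-chain $c$.}
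\end{equation}
In other words, the mass of an $n$-chain cannot be moved by a homology. We exploit this rigidity by contracting the chain towards a point.

\begin{lem}\label{lem:mono}
Let $z$ be a Lipschitz $n$-chain and suppose that $B(x,r)$ does not meet $|\partial z|$. Then
$$\Theta_z(x)\leq L^n\, r^{-n}\,\mu_z\big(B(x,r)\big).$$
If in addition $x\in\spt\mu_z$, then $\Theta_z(x)\geq c_n(2L)^{-n}$.
\end{lem}

\begin{proof}
Set $h_t(y)=\sigma_{xy}(t)$. The map $h_t$ is $Lt$-Lipschitz and satisfies $d(x,h_t(y))=t\,d(x,y)$. Fix $0<t<1$ and let $\Pi$ be the prism operator of the homotopy $(h_s)_{t\leq s\leq 1}$. It preserves Lipschitz chains, and
$$z=(h_t)_*z+\partial\Pi z+\Pi\partial z.$$
The second term has no mass by~\eqref{eq:boundary}. The third term avoids $B(x,tr)$ because $|\partial z|$ avoids $B(x,r)$. Since the preimage of $B(x,tr)$ under $h_t$ is $B(x,r)$, the rules~\eqref{eq:rules} give
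$$\mu_z\big(B(x,tr)\big)\leq \mu_{(h_t)_*z}\big(B(x,tr)\big)\leq (Lt)^n\,\mu_z\big(B(x,r)\big).$$
The first assertion follows upon dividing by $(tr)^n$ and letting $t$ tend to zero.

Suppose now $x\in\spt\mu_z$ and let $0<\rho\leq r/2$. By~\eqref{eq:density}, there is $x'\in B(x,\rho)$ with $\Theta_z(x')\geq c_n$. The first assertion applies to the ball $B(x',\rho)$ and yields
$$\mu_z\big(B(x,2\rho)\big)\geq\mu_z\big(B(x',\rho)\big)\geq c_nL^{-n}\rho^n.$$
We conclude by letting $\rho$ tend to zero.
\end{proof}

We come to the heart of the matter. The theorem of Stepr\=ans~\cite{Steprans} states that an abelian group $G$, of any cardinality, is free if there is a function $\|\cdot\|\colon G\to[0,\infty)$ with
$$\|a+b\|\leq\|a\|+\|b\|,\qquad \|ma\|=|m|\,\|a\|,\qquad \inf_{a\neq 0}\|a\|>0$$
for all $a,b\in G$ and $m\in\ZZ$.

\begin{lem}\label{lem:free}
The group $H_n(X,U)$ is free abelian for every open set $U\se X$.
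\end{lem}

\begin{proof}
We can assume $U\neq X$. Given a Lipschitz $n$-chain $z$ with $|\partial z|\se U$, define
$$\|z\|=\sup_{x\in X\setminus U}\Theta_z(x).$$
Since $|\partial z|$ is compact, there is a single $r>0$ such that $B(x,r)$ avoids $|\partial z|$ for all $x\notin U$. Lemma~\ref{lem:mono} then shows that $\|z\|\leq L^nr^{-n}\mu_z(X)$, which is finite.

By~\eqref{eq:rules}, the function $\|\cdot\|$ is subadditive and satisfies $\|mz\|=|m|\,\|z\|$. It vanishes on chains in $U$, and by~\eqref{eq:boundary} it vanishes on boundaries of Lipschitz chains. It therefore descends to $H_n(X,U)$.

Finally, suppose that the class of $z$ is non-trivial. By Lemma~\ref{lem:detect}, there is a point of $\spt\mu_z$ outside $U$. The second assertion of Lemma~\ref{lem:mono} now gives $\|z\|\geq c_n(2L)^{-n}$. Thus the theorem of Stepr\=ans applies.
\end{proof}

\section{The dimension}

We now prove the theorem. The inequality $\dim K\leq\dim X$ holds for every subset $K$ of a metric space~\cite[\S4.1]{Engelking}.

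Next, we check that $\lr X$ is at most the supremum of $\dim K$ over compact sets; this too holds in any metric space. Let $\fhi$ and $\pi$ be as in the definition of the Lipschitz rank, with $k\geq 1$. By the area formula, $\pi\circ\fhi$ has an invertible derivative at some interior point $a$. It has therefore degree $\pm1$ over the point $y=\pi(\fhi(a))$ on a small ball around $a$. Let $K$ be the image of $\fhi$. Every continuous map $K\to\RR^k$ that is uniformly close enough to $\pi$ must then take the value $y$. In other words $y$ is a stable value, and this implies $\dim K\geq k$~\cite[Thm.~VI.1]{Hurewicz-Wallman}.

\smallskip
It remains to prove $\dim X\leq\lr X$, and this is a local question. Indeed, $Y\se X$ implies $\lr Y\leq\lr X$ since Lipschitz maps to $\RR^k$ extend. On the other hand, every open cover of $X$ has a locally finite closed refinement, and the dimension of $X$ is the supremum of the dimensions of the members of such a cover~\cite[\S4.1]{Engelking}. We can therefore assume that $X$ satisfies~\eqref{eq:cone} and~\eqref{eq:balls}. We can further assume that $n=\lr X$ is finite. If $n=0$, then $X$ contains no non-trivial geodesic and is a point. Suppose thus $n\geq 1$.

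\smallskip
We claim that for every non-empty open set $U\se X$, every continuous map $f\colon U\to\Sph^n$ is null-homotopic.

The space $X$ is contractible and hence $\widetilde H_j(U)\cong H_{j+1}(X,U)$. By~\eqref{eq:vanish} and Lemma~\ref{lem:free}, the group $H_j(U)$ vanishes for $j\geq n$ and is free for $j=n-1$. The universal coefficient theorem gives
$$H^j(U;G)\cong \mathrm{Hom}\big(H_j(U),G\big)\oplus\mathrm{Ext}\big(H_{j-1}(U),G\big)=0$$
for all $j\geq n$ and all abelian groups $G$. Let $w\colon W\to U$ be a weak homotopy equivalence from a CW complex. The obstructions to a null-homotopy of $f\circ w$ lie in the groups $H^j(W;\pi_j(\Sph^n))$ for $j\geq n$, see e.g.~\cite[Ch.~8]{Spanier}. All these groups vanish, so that $f\circ w$ is null-homotopic.

To return from $W$ to $U$, set $\rho(x)=\min\{1,d(x,X\setminus U)\}$. Choose a locally finite cover of $U$ by non-empty open sets $V_i$ refining the cover by the balls $B(y,\rho(y)/4)$ for $y\in U$, and pick $x_i\in V_i$. If $x\in V_i\se B(y,\rho(y)/4)$, then
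$$d(x,x_i)<\rho(y)/2<\rho(x).$$
Let $P$ be the nerve of this cover and let $g$ be the straight extension of $i\mapsto x_i$. If $x$ lies in the intersection corresponding to a simplex, then $g$ maps that simplex into $B(x,\rho(x))\se U$. In particular $g$ ranges in $U$. A partition of unity gives a continuous map $p\colon U\to P$, and the geodesics $\sigma$ provide a homotopy within $U$ from the identity to $g\circ p$. Since $P$ is a CW complex, $g$ factors through $w$ up to homotopy. Hence $f\simeq f\circ g\circ p$ is null-homotopic, as claimed.

\smallskip
Recall that a metric space has covering dimension at most $n$ if and only if every continuous map from a closed subset to $\Sph^n$ extends to the whole space~\cite[\S3.2]{Engelking}. Let thus $A\se X$ be closed and non-empty, and let $f\colon A\to\Sph^n$ be continuous. By Tietze's theorem and radial projection, $f$ extends to an open neighbourhood of $A$. The claim shows that $f$ is null-homotopic. Since constant maps extend to $X$, so does $f$ by Borsuk's homotopy extension theorem. This proves $\dim X\leq n$.

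The statement on the geometric dimension now follows from~\cite[Thm.~A]{Kleiner}. The freeness statement is Lemma~\ref{lem:free}, the case of a point being obvious. The proof of the theorem is complete.

\medskip
We turn to the corollary. In the setting of~(a), Kleiner proved that the asymptotic cones have geometric dimension $k$ and that the Tits boundary has geometric dimension $k-1$~\cite[Thm.~C]{Kleiner}. These spaces are complete and are respectively \cat and CAT($1$), so that the theorem applies.

\smallskip
For~(b), let $X_\omega$ be the ultralimit of pointed spaces $X_i$ as in the statement. The bicombings pass to the limit, and by the theorem it suffices to prove $\lr X_\omega\leq n$. Consider maps $\fhi$ and $\pi$ as in the definition of $\lr X_\omega$, in some dimension $k\geq 1$. Endow $\RR^k$ with the sup-norm. We restrict $\fhi$ to a small cube around a point where $\pi\circ\fhi$ has an invertible derivative, and we compose with affine maps. In this way we can assume that $\fhi$ is defined on $[-1,1]^k$ and that $\pi\circ\fhi$ is within $1/4$ of the identity.

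Let $\Lambda\geq1$ bound the Lipschitz constants of $\fhi$ and $\pi$. Triangulate the cube by simplices of diameter at most $\delta=1/(20\Lambda^2)$ and let $F$ be the image under $\fhi$ of the set of vertices. Since $F$ is finite, it admits a $2$-bi-Lipschitz embedding $\iota$ into some $X_i$. Let $\fhi'\colon[-1,1]^k\to X_i$ be the straight extension of the map $\iota\circ\fhi$ on vertices, and let $\pi'\colon X_i\to\RR^k$ be a $2\Lambda$-Lipschitz extension of $\pi\circ\iota^{-1}$. If $q$ lies in a simplex with a vertex $v$, then $d(\fhi'(q),\fhi'(v))\leq2\Lambda\delta$ by~\eqref{eq:balls}, and hence
$$\big\|\pi'(\fhi'(q))-q\big\|\leq 4\Lambda^2\delta+\tfrac14+\delta\leq\tfrac12.$$
By Brouwer's theorem, the image of $\pi'\circ\fhi'$ contains $[-1/2,1/2]^k$. Therefore $k\leq\lr X_i=\dim X_i\leq n$, as required.

\smallskip
As for~(c), the mapping class group is quasi-isometric to an injective metric space~\cite{HHP}, and injective spaces admit conical bicombings~\cite{Lang}. Each of its asymptotic cones is thus bi-Lipschitz to a space with a conical bicombing. Behrstock and Minsky~\cite{Behrstock-Minsky} proved that the maximal dimension of a locally compact subset of such a cone is $3g-3$. By the theorem, this is the dimension of the cone itself.

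\end{document}
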